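\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Ancient solutions to the Boltzmann and Landau equations]{\textbf{Classifying finite energy ancient solutions to the homogeneous Boltzmann and Landau equations}}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove Villani's conjecture on eternal solutions of the spatially homogeneous Boltzmann equation in $\R^3$ for all inverse power law interactions, and for the Landau equation including the Coulomb case: an ancient weak solution with finite energy is a stationary Maxwellian. As in Chen's classification of ancient affine curve shortening flows \cite{Chen}, a monotone quantity is shown to be extremal in the distant past. The necessary compactness comes from a blow-down argument. A second argument treats Maxwell molecules, with or without angular cutoff, and applies to measures.
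\end{abstract}

\maketitle

\section{Introduction}

The spatially homogeneous Boltzmann equation governs the probability density $f_t(v)$, $v\in\R^3$, of the velocities in a dilute gas. For two velocities $v,v_*$ put
$$z=v+v_*,\qquad r=|v-v_*|,\qquad k=(v-v_*)/r .$$
A collision preserves $z,r$ and changes $k$. We give $S^2$ its invariant probability measure, so that $dv\,dv_*=dk\,d\mu$ with $d\mu=\frac{\pi}{2}r^2\,dz\,dr$. With $F_t=f_t(v)f_t(v_*)$ and $\Phi=\varphi(v)+\varphi(v_*)$, the equation reads
\begin{equation}\label{eq}
\frac{d}{dt}\int\varphi f_t\,dv=\frac12\int r^{\gamma}\Big(\int_{S^2}F_t\,\cL\Phi\,dk\Big)d\mu,\qquad \varphi\in C_c^\infty(\R^3).
\end{equation}
The operator $\cL$ acts on the variable $k$ by
\begin{equation}\label{L}
\cL g(k)=\text{p.v.}\int_{S^2}\big(g(\sigma)-g(k)\big)b(\theta)\,d\sigma,\qquad b\geq0,\quad 0<\int_{S^2}\theta^2b\,d\sigma<\infty,
\end{equation}
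where $\theta$ is the angle between $k$ and $\sigma$. We say that there is no cutoff if
\begin{equation}\label{nc}
b(\theta)\geq b_0\theta^{-2-2s}\quad\text{for }0<\theta\leq\theta_0,
\end{equation}
with some $b_0,\theta_0>0$ and $0<s<1$. The potential $|x|^{-p}$, $p>1$, gives such a kernel with $s=1/p$ and $\gamma=1-4/p$. Taking $\cL=\Delta_{S^2}$ instead gives the Landau equation, in which $\gamma=-3$ is the Coulomb interaction. The cases $\gamma>0$, $\gamma=0$ and $\gamma<0$ are called hard potentials, Maxwell molecules and soft potentials. Weak solutions for very soft potentials were constructed by Villani \cite{V1}. Their convergence to equilibrium was studied by Carlen, Carvalho and Lu \cite{CCL}, among others. Global regularity for very soft potentials was obtained in \cite{GS} and \cite{ISV}, from which we take this way of writing the two equations.

A solution is ancient if it is defined on an interval $(-\infty,T_0)$, and eternal if $T_0=\infty$. The obvious examples are the Maxwellians, that is, the isotropic Gaussian densities. Villani conjectured that there is no other eternal solution of finite energy, see \cite{V3}. This is known for the Landau equation with $\gamma=0$, which is essentially linear \cite{V2,V3}, and Cabannes \cite{Ca} proved it for a simplified model. For the Boltzmann equation with $\gamma=0$, Bobylev and Cercignani proved it when the moments of all orders are finite, and they constructed nonstationary eternal solutions of infinite energy, see \cite{BC,V3}. Lu and Mouhot \cite{LM} proved the conjecture for hard potentials with cutoff, including hard spheres, by finding a rate of convergence to equilibrium which depends only on the conserved quantities. Their argument needs the production of higher moments, which does not occur for $\gamma\leq0$. To our knowledge the conjecture has remained open for the Boltzmann equation with Maxwell molecules, and for both equations with soft potentials.

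We follow the strategy by which Chen \cite{Chen}, using a rescaling idea of Wang \cite{Wang}, showed that compact convex ancient solutions of the affine curve shortening flow are ellipses. He finds times tending to $-\infty$ at which the affine isoperimetric ratio is almost maximal. Since the ratio increases along the flow, it is then maximal at every time. For us the entropy replaces this ratio, and Gibbs' inequality replaces the affine isoperimetric inequality. What has to be supplied is the compactness that Chen gets from John's lemma and Blaschke's theorem. As $t\to-\infty$, the energy might be carried by fewer and fewer particles of higher and higher speed, while the rest of the gas collapses to a Dirac mass. We exclude this by blowing down the distribution of energy.

Let $\cE(g)$ be the Dirichlet form of $\cL$, equal to $\frac12\iint (g(\sigma)-g(k))^2b\,d\sigma dk$ or to $\int|\nabla g|^2dk$, and put
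$$H(f)=\int f\log f\,dv,\qquad D(f)=\int r^\gamma\,\cE(\sqrt F)\,d\mu .$$
The first two derivatives of $\Phi$ in $k$ are bounded by $Cr^2\|\nabla^2\varphi\|_\infty$. Taylor's formula, and the symmetry of $\cL$ with the Cauchy--Schwarz inequality as in \cite{V1}, give respectively
\begin{gather}
|\cL\Phi|\leq Cr^2\|\nabla^2\varphi\|_\infty,\label{b1}\\
\Big|\int F\,\cL\Phi\,dk\Big|\leq Cr^2\|\nabla^2\varphi\|_\infty\,\cE(\sqrt F)^{1/2}\Big(\int F\,dk\Big)^{1/2}.\label{b2}
\end{gather}
A \emph{weak solution with finite energy} is a weakly continuous family of probability densities with the following properties. The momentum $\int vf_t$ and the energy $\int|v|^2f_t<\infty$ are constant. For times outside a null set the entropy is finite and
\begin{equation}\label{ent}
H(f_{t_2})+\int_{t_1}^{t_2}D(f_t)\,dt\leq H(f_{t_1}),\qquad t_1<t_2 .
\end{equation}
If $\gamma>0$, the moment $m(t)=\int|v|^{2+\gamma}f_t$ is locally integrable. Finally, \eqref{eq} holds after integration in time; its right side makes sense for $\gamma>-4$ by \eqref{b1} and \eqref{b2}. The usual entropy dissipation is at least $2D$, so \eqref{ent} is a consequence of the $H$-theorem. No bound on the entropy or on higher moments is assumed as $t\to-\infty$.

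\begin{theorem}\label{t1}
Let $-4<\gamma\leq1$. Every ancient weak solution with finite energy of the Boltzmann equation without cutoff, or of the Landau equation, is a stationary Maxwellian.
\end{theorem}

When $\gamma=0$, the right side of \eqref{eq} is $\frac12\iint\cL\Phi\,df_t\,df_t$, which makes sense for measures. In this case neither \eqref{nc} nor the entropy is needed.

\begin{theorem}\label{t2}
Let $\gamma=0$ and let $\cL$ be as in \eqref{L}. An ancient solution of \eqref{eq} consisting of probability measures with constant momentum and constant finite energy is a stationary Maxwellian or a stationary Dirac mass.
\end{theorem}

Together with \cite{LM}, this proves the conjecture for hard spheres and all inverse power laws. Soft potentials with an angular cutoff are not covered.

By translating and dilating $v$ and changing $t$ affinely, we assume from now on that the solution is defined for $t\leq0$, that $0$ is not an exceptional time in \eqref{ent}, and that
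\begin{equation}\label{norm}
\int f_t=1,\qquad\int vf_t=0,\qquad\int|v|^2f_t=1 .
\end{equation}
We denote by $M$ the Maxwellian satisfying \eqref{norm}. Gibbs' inequality says that $H(f)\geq H(M)$ under \eqref{norm}, with equality only for $f=M$.

\section{Proof of the main theorem for hard and soft potentials}

We begin with a lemma, in the spirit of Povzner's inequality, which says that energy moves from high speeds to low speeds. Fix a smooth nonincreasing function $\zeta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The energy below speed $R$ is measured by
$$Z(t,R)=\int\eta_Rf_t\,dv,\qquad \eta_R(v)=|v|^2\zeta(|v|/R).$$
It increases to $1$ as $R\to\infty$. For $\gamma<0$ put $a=1+\gamma/4\in(0,1)$.

\begin{lemma}\label{l1}
For $R\geq16$ we have $\partial_tZ(t,R)=P(t,R)+e(t,R)$, where for every $K\geq4$
\begin{equation}\label{flux}
P(t,R)\geq c_KR^\gamma\big(Z(t,KR)-Z(t,2R)\big),\qquad c_K>0 .
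\end{equation}
If $\gamma<0$, then $P\leq CR^\gamma$ and $|e|\leq CR^{-a}(R^\gamma+D(f_t))$. If $\gamma>0$, then $|e|\leq CR^{-1}m(t)$.
\end{lemma}

\emph{Proof.} Take $\varphi=\eta_R$, whose second derivatives are bounded independently of $R$, and put $J_R(v,v_*)=r^\gamma\cL\Phi$. This function is symmetric, and $J_R(v,v_*)=R^{\gamma+2}J_1(v/R,v_*/R)$. If $|v|^2+|v_*|^2\leq R^2$, then $\Phi$ is independent of $k$ and $J_R=0$. Moreover
\begin{equation}\label{J}
|J_R|\leq Cr^{\gamma+2},\qquad\text{and}\qquad |\nabla J_R|\leq CR^{-1}r^{\gamma+2}\ \text{ if } r\geq R/4 .
\end{equation}
The first bound is \eqref{b1}. For the second, take $R=1$. The operator $\cL$ commutes with $\partial_z$, $\partial_r$ and the infinitesimal rotations $\Omega$ of $k$. For $r\geq1/4$ the functions $\partial_z\Phi$, $\partial_r\Phi$ and $r^{-1}\Omega\Phi$ have $C^2(S^2)$ norm at most $Cr^2$, which gives the bound.

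Define $P(t,R)=\int J_R(v,0)f_t\,dv$. In the Boltzmann case, a collision of $v$ with $0$ produces $v',v_*'$ with $|v'|=|v|\cos\frac\theta2$ and $|v'_*|=|v|\sin\frac\theta2$. So $|v|^{-\gamma}J_1(v,0)$ equals
$$\int\Big[|v'|^2\big(\zeta(|v'|)-\zeta(|v|)\big)+|v_*'|^2\big(\zeta(|v_*'|)-\zeta(|v|)\big)\Big]b\,d\sigma .$$
In the Landau case it equals $|v|^2\big(1-\zeta(|v|)-\frac12|v|\zeta'(|v|)\big)$. In both cases $J_1(v,0)$ is continuous and nonnegative, and it is positive for $|v|\geq2$; in the first case this follows from \eqref{nc}. Hence $J_1(v,0)\geq c_K(\eta_K-\eta_2)(v)$, and \eqref{flux} follows by scaling. Also $P\leq Cm_R$, where
$$m_R=\int_{|v|>R/2}|v|^{\gamma+2}f_t\,dv .$$
Note that $m_R\leq CR^\gamma$ if $\gamma<0$, and $m_R\leq m(t)$ if $\gamma>0$.

To estimate $e$, consider first the pairs with $|v_*|\leq R/4$. If $|v|\leq R/2$, then $J_R(v,v_*)=J_R(v,0)=0$. If $|v|>R/2$, then $r>R/4$, and \eqref{J} gives
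$$|J_R(v,v_*)-J_R(v,0)|\leq CR^{-1}|v|^{\gamma+2}|v_*| .$$
The set $\{|v_*|>R/4\}$ has mass at most $16R^{-2}$. So these pairs, together with those having $|v|\leq R/4$, contribute $P+O(R^{-1}m_R)$ to \eqref{eq}.

There remain the pairs with $|v|,|v_*|>R/4$. If $\gamma>0$ they contribute $O(R^{-2}m(t))$, and we are done. Let $\gamma<0$. Where $r>\sqrt R$ we have $|J_R|\leq CR^{\gamma/2}r^2$, so this part contributes at most $CR^{\gamma/2-2}\leq CR^{\gamma-a}$. If $r\leq\sqrt R\leq R/4$ and $\Phi$ is not constant on the sphere with parameters $(z,r)$, then $|v|,|v_*|>R/4$ on the whole sphere. By \eqref{b2} and the Cauchy--Schwarz inequality, these spheres contribute at most
$$CD^{1/2}\big(R^{(\gamma+4)/2}R^{-4}\big)^{1/2}=CR^{-a}(R^\gamma D)^{1/2}\leq CR^{-a}(R^\gamma+D).$$
This proves the lemma. \qed

\medskip
Next we bound the entropy by its dissipation. The constants in the coercivity estimates of \cite{ADVW} and \cite{De} depend on a bound for the entropy, which we do not have. We use instead the link between collisions and the $L^4$ norm of Schr\"odinger waves, familiar from work on sharp Strichartz inequalities such as \cite{Fo}. For the Landau equation set $s=\theta_0=1$.

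\begin{lemma}\label{l2}
Let $f\geq0$ satisfy \eqref{norm}, and suppose $\int_{|v|\leq R}|v|^2f\geq\frac12$ for some $R\geq10$. Then for every set $A$ of measure $|A|\leq1$,
\begin{equation}\label{ui}
\int_Af\leq CR^6(1+D(f))\,|A|^{s/72}.
\end{equation}
Moreover $H(f)\leq C\log R+C\log(2+D(f))$.
\end{lemma}

\emph{Proof.} Let $G\geq0$ be a function on $S^2$, and let $G_\theta$ be its average over caps of radius $\theta\leq\theta_0$. Then $G_\theta\leq C\theta^{-2}\int G$ and
\begin{equation}\label{cap}
\|G-G_\theta\|_2^2\leq C\theta^{-2}\iint_{\text{dist}(k,\sigma)\leq\theta}(G(\sigma)-G(k))^2\,d\sigma dk\leq C\theta^{2s}\cE(G).
\end{equation}
The last inequality follows from \eqref{nc}, or from integration along geodesics in the Landau case. Writing $G^2=G(G-G_\theta)+GG_\theta$, we obtain for every $S\subset S^2$
$$\int_SG^2\leq C\theta^{2s}\cE(G)+C\theta^{-2}\int_SG\int_{S^2}G .$$
Apply this to $G=g(v)g(v_*)$, where $g=\sqrt f$, and to $S=\{k:v\in A\}$. Multiply by $\omega(r)=\min(r,r^{-4})\leq\min(r,r^\gamma)$ and integrate with respect to $\mu$. This gives
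\begin{equation}\label{X}
\int_Af(v)\int\omega(r)f(v_*)\,dv_*dv\leq C\theta^{2s}D(f)+C\theta^{-2}X(g1_A,g)X(g,g),
\end{equation}
where $X(g_1,g_2)^2=\int r\big(\int g_1(v)g_2(v_*)\,dk\big)^2d\mu$.

Put $u_j(x,\tau)=\int e^{i(x\cdot v+\tau|v|^2)}g_j(v)\,dv$. The product $u_1u_2$ is the Fourier transform of the image of $g_1(v)g_2(v_*)\,dv\,dv_*$ under the map $(v,v_*)\mapsto(z,\frac12(|z|^2+r^2))$. This image has density $\frac\pi2r\int g_1(v)g_2(v_*)\,dk$. By Plancherel's theorem, $X(g_1,g_2)=c\|u_1u_2\|_{L^2(\R^4)}$. Strichartz's inequality \cite{St} states that $\|u_j\|_{L^{10/3}(\R^4)}\leq C\|g_j\|_2$. Interpolating with $\|u_j\|_\infty\leq\|g_j\|_1$ gives $\|u_j\|_4\leq C\|g_j\|_{12/7}$, so
$$X(g_1,g_2)\leq C\|g_1\|_{12/7}\|g_2\|_{12/7}.$$
By H\"older's inequality and \eqref{norm}, $\|g\|_{12/7}\leq C$ and $\|g1_A\|_{12/7}\leq|A|^{1/12}$. With $\theta=\theta_0|A|^{1/48}$, the right side of \eqref{X} is therefore at most $C(1+D(f))|A|^{s/24}$.

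For every $v$, the set $\{v_*:|v_*|\leq R,\ |v-v_*|\geq0.1\}$ has mass at least $1/(4R^2)$. Indeed, if $|v|\leq0.4$, the ball $B(v,0.1)$ carries energy at most $\frac14$, so this set carries energy at least $\frac14$. If $|v|>0.4$, the ball lies in a half-space at distance $0.3$ from the mean. Its mass is then at most $1/1.09$ by the one-sided Chebyshev inequality, while $\{|v_*|>R\}$ has mass at most $0.01$. Consequently
$$\int\omega(r)f(v_*)\,dv_*\geq\tfrac14R^{-2}(R+|v|)^{-4}.$$
Splitting $A$ at $|v|=L\geq1$, we find $\int_Af\leq L^{-2}+CR^6L^4(1+D(f))|A|^{s/24}$. The choice $L=|A|^{-s/144}$ gives \eqref{ui}.

Finally $|\{f>\lambda\}|\leq1/\lambda$, so with $N=CR^6(1+D(f))\geq1$ we have
$$H(f)\leq\int_1^\infty\Big(\int_{\{f>\lambda\}}f\Big)\frac{d\lambda}{\lambda}\leq\int_1^\infty\min(1,N\lambda^{-s/72})\frac{d\lambda}\lambda=\frac{72}{s}(1+\log N).$$
This proves the lemma. \qed

\medskip
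The next lemma is a compactness argument of the type introduced by Lions \cite{Li}.

\begin{lemma}\label{l3}
Let $f_n\geq0$ satisfy \eqref{norm}. Suppose that $D(f_n)\to0$ and
$$\lim_{R\to\infty}\limsup_{n\to\infty}\int_{|v|>R}|v|^2f_n=0 .$$
Then $H(f_n)\to H(M)$ along a subsequence.
\end{lemma}

\emph{Proof.} For large $n$, \eqref{ui} holds for $f_n$ with a fixed constant. Let $\bar F_n$ be the average of $F_n$ in $k$. The operator $G\mapsto G_{\theta_0}$ is compact and self-adjoint, and it fixes only the constants. So \eqref{cap} bounds the variance of $G$ by $C\cE(G)$, and therefore
$$\int|F_n-\bar F_n|\,dk\leq C\cE(\sqrt{F_n})^{1/2}\Big(\int F_n\,dk\Big)^{1/2}.$$
It follows that $F_n-\bar F_n\to0$ in $L^1(\{\epsilon\leq r\leq1/\epsilon\})$. On the complement $F_n$ and $\bar F_n$ have the same mass, and by \eqref{ui} and \eqref{norm} this mass tends to $0$ with $\epsilon$, uniformly in $n$. Integrating in $v_*$, we get $f_n-Q^+(f_n)\to0$ in $L^1$, where $Q^+(f)=\int\bar F\,dv_*$ is the gain term with constant kernel.

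We use Lions' regularity theorem in the form given in \cite{BD}:
$$\|\nabla Q^+(f)\|_{L^2}\leq C\|(1+|v|)f\|_{L^2}^2 .$$
Let $f_n^\lambda=\min(f_n,\lambda)1_{\{|v|\leq\lambda\}}$. For fixed $\lambda$ the functions $Q^+(f_n^\lambda)$ are supported in a fixed ball, so they are precompact in $L^1$ by Rellich's theorem. Also $\|Q^+(f_n)-Q^+(f_n^\lambda)\|_1\leq2\|f_n-f_n^\lambda\|_1$, which tends to $0$ as $\lambda\to\infty$, uniformly in $n$. Hence a subsequence of $f_n$ converges in $L^1$ and almost everywhere to some $f$ with $F=\bar F$. By the classical characterization of equilibria (see \cite{V3}), such an $f$ is a Maxwellian. No energy is lost in the limit, so $f=M$.

By \eqref{ui}, $\int_{\{f_n>\lambda\}}f_n\log f_n\to0$ as $\lambda\to\infty$, uniformly in $n$. So the positive part of $f_n\log f_n$ converges in $L^1$. Fatou's lemma for the negative part gives $\limsup H(f_n)\leq H(M)$, and Gibbs' inequality finishes the proof. \qed

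\medskip
We will also use an elementary fact about functions which are finite for all negative times.

\begin{lemma}\label{l4}
Let $h:(-\infty,0]\to\R$ be nonincreasing, with $-h'\geq d\geq0$ almost everywhere. Let $C_0>0$ and $\Lambda$ be constants. If $h\leq C_0(\Lambda+\log(2+d))$ on a set $E\subset(-\infty,t]$ of measure at least $1$, then $h(t)\leq C_0(\Lambda+\log(4+2C_0))$.
\end{lemma}

\emph{Proof.} Put $u=h/C_0-\Lambda$ and suppose $u(t)\geq\log4$. Then $d\geq e^u/2$ on $E$. The positive nondecreasing function $e^{-u}$ thus has derivative at least $1/(2C_0)$ almost everywhere on $E$. Hence $e^{-u(t)}\geq1/(2C_0)$. \qed

\medskip
\emph{Proof of Theorem \ref{t1} for $\gamma\neq0$.} Put $h(t)=H(f_t)-H(M)\geq0$ at the nonexceptional times, and extend $h$ to a nonincreasing function. Write $D(t)=D(f_t)$. By \eqref{ent}, $-h'\geq D$ almost everywhere and $\int_t^0D\leq h(t)$. Constants may now depend on the solution. The first three steps prove that, for some $\beta>0$ and all $R\geq1$,
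\begin{equation}\label{tight}
\limsup_{T\to\infty}\frac1T\int_{-T}^0\big(1-Z(t,R)\big)\,dt\leq CR^{-\beta}.
\end{equation}

Step 1. Suppose $\gamma>0$. Let $R$ run through $R_0,2R_0,4R_0,\dots$, where $R_0\geq16$. The function $\eta_{4R}-\eta_{2R}$ vanishes unless $R\geq|v|/8$, so
$$\sum_RR^\gamma\big(Z(t,4R)-Z(t,2R)\big)\geq8^{-\gamma}\big(m(t)-(4R_0)^\gamma\big).$$
Jensen's inequality for the probability density $|v|^2f_t$ gives
$$\sum_R\big(1-Z(t,R)\big)\leq C\int|v|^2\log(2+|v|^\gamma)f_t\leq C\log(2+m(t)).$$
Integrate Lemma \ref{l1} with $K=4$ over $[t,0]$ and sum over $R$. For $I(t)=\int_t^0m$ we get
$$I(t)\leq(4R_0)^\gamma|t|+C\log(2+m(t))+CR_0^{-1}I(t).$$
Fix $R_0$ so large that the last term is absorbed. Lemma \ref{l4}, applied to $I$ with $d=m$, $E=[t-1,t]$ and $\Lambda=1+|t|$, gives $I(t)\leq C(1+|t|)$. Since $1-Z(t,R)\leq R^{-\gamma}m(t)$, this proves \eqref{tight} with $\beta=\gamma$.

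\smallskip
Step 2. Suppose $\gamma<0$, here and in Step 3. We show that the entropy grows slowly enough for the solution to be blown down. By Lemma \ref{l1},
$$|Z(0,R)-Z(t,R)|\leq CR^\gamma|t|+CR^{-a}h(t).$$
Since $Z(0,R)\to1$, we have $Z(t,R)\geq\frac12$ for $R=C(1+|t|+h(t))^N$, where $N=\max(1/|\gamma|,1/a)$ and $C$ is large. Lemma \ref{l2}, with radius $2R$, gives for almost every $t$
$$h(t)\leq C\log(2+|t|)+C\log(1+h(t))+C\log(2+D(t)).$$
The middle term can be absorbed. Lemma \ref{l4}, with $E$ of full measure in $[t-1,t]$, then yields $h(t)\leq C\log(2+|t|)$. Consequently
\begin{equation}\label{err}
\int_{-T}^0|e(t,R)|\,dt\leq CR^{-a}\big(R^\gamma T+\log(2+T)\big).
\end{equation}

For $\tau\leq0$ and $\rho\in2^{\mathbb Z}$ define the blow-down
$$Z_T(\tau,\rho)=Z(T\tau,T^{1/|\gamma|}\rho).$$
By \eqref{err}, the contribution of $e$ to $Z_T(\cdot,\rho)$ on a bounded interval tends to $0$ as $T\to\infty$. The contribution of $P$ has Lipschitz constant at most $C\rho^\gamma$, and $Z_T(0,\rho)\to1$. So every sequence $T\to\infty$ has a subsequence along which $Z_T\to w$, locally uniformly in $\tau$ for each $\rho$. The limit takes values in $[0,1]$ and is nondecreasing in both variables. For dyadic $K\geq4$ and $\tau_1<\tau_2$ it satisfies
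\begin{gather}
1-w(\tau,\rho)\leq C\rho^\gamma|\tau|,\label{w1}\\
w(\tau_2,\rho)-w(\tau_1,\rho)\geq c_K\rho^\gamma\int_{\tau_1}^{\tau_2}\big(w(\tau,K\rho)-w(\tau,2\rho)\big)\,d\tau.\label{w2}
\end{gather}

\smallskip
Step 3. We prove that $w\equiv1$. The reason is that energy reaches $\rho=0$ in finite time, as mass does in Filippov's fragmentation model \cite{Fi}.

Let $\ell=\inf w=\lim_{\tau\to-\infty}w(\tau,0+)$, put $y=w-\ell$, and fix $\delta>0$. Replacing $w$ by $w(2^{j|\gamma|}\tau,2^j\rho)$ changes neither $\ell$ nor \eqref{w1} and \eqref{w2}. Taking $j$ large, we may assume $y(\tau,0+)\leq\delta$ for $\tau\leq-1$. Apply \eqref{w2} with $K=4$ at $\rho,\rho/2,\rho/4,\dots$, bound each left side by $y(\tau_2,\rho)$, and add the resulting bounds for the integrals. We obtain
$$\int_{\tau_1}^{\tau_2}\big(y(\tau,4\rho)-y(\tau,0+)\big)\,d\tau\leq C_1\rho^{|\gamma|}y(\tau_2,\rho).$$
If $\tau_2=\tau_1+2C_1\rho^{|\gamma|}\leq-1$, it follows that
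$$y(\tau_1,4\rho)\leq\delta+\tfrac12y(\tau_2,\rho).$$
Choose a dyadic $\rho_0$, independent of $\delta$, with $2C_1\sum_{i\geq0}(4^{-i}\rho_0)^{|\gamma|}\leq1$. Starting from $\tau_1=-2$, we can iterate the last inequality with $\rho=\rho_0,\rho_0/4,\dots$ without passing the time $-1$. This gives $y(-2,4\rho_0)\leq2\delta$. Now \eqref{w2} on $[-3,-2]$ and \eqref{w1} imply
$$\frac{2\delta}{c_K\rho_0^\gamma}\geq y(-3,K\rho_0)-2\delta\geq1-\ell-3C(K\rho_0)^\gamma-2\delta .$$
Letting $\delta\to0$ and then $K\to\infty$ shows that $\ell=1$.

Every subsequential limit is thus equal to $1$. So for each dyadic $\epsilon>0$ we have $Z(t,\epsilon T^{1/|\gamma|})\to1$ as $T\to\infty$, uniformly for $t\in[-T,0]$. It remains to control the intermediate speeds. For $R'\geq16$, \eqref{flux} and \eqref{err} give
$$\int_{-T}^0\big(Z(t,4R')-Z(t,2R')\big)\,dt\leq C(R')^{|\gamma|}+C(R')^{-a}T+C(R')^{|\gamma|-a}\log(2+T).$$
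Fix $R\geq16$ and sum over those $R'=R,2R,4R,\dots$ which do not exceed $\epsilon T^{1/|\gamma|}$. The last terms add up to $o(T)$, so
$$\frac1T\int_{-T}^0\big(Z(t,\epsilon T^{1/|\gamma|})-Z(t,2R)\big)\,dt\leq C\epsilon^{|\gamma|}+CR^{-a}+o(1).$$
Letting $T\to\infty$ and then $\epsilon\to0$ proves \eqref{tight} with $\beta=a$.

\smallskip
Step 4. Now let $\gamma\neq0$ have either sign. By \eqref{tight}, for some fixed large $R$ the set of times with $Z(t,R)\geq\frac12$ has infinite measure in every half-line $(-\infty,t_0]$. By Lemma \ref{l2}, $h\leq C\log(2+D)$ almost everywhere on this set. Lemma \ref{l4} shows that $h$ is bounded, and hence $\int_{-\infty}^0D\,dt<\infty$.

Given $n$, it follows from \eqref{tight} and Chebyshev's inequality that for large $T$ the inequality
$$\sum_{j=1}^n2^{j\beta/2}\big(1-Z(t,2^j)\big)\leq C_2$$
holds on at least half of $[-T,0]$, with $C_2$ independent of $n$. The set $\{D>1/n\}$ has finite measure. So the inequality holds at some nonexceptional time $t_n\leq-n$ with $D(t_n)\leq1/n$. The densities $f_{t_n}$ satisfy the hypotheses of Lemma \ref{l3}, and therefore $h(t_n)\to0$ along a subsequence.

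For any fixed $t$ and large $n$, Gibbs' inequality and the monotonicity of the entropy now give
$$0\leq h(t)\leq h(t_n)\to0 .$$
Thus $f_t=M$ for almost every $t$, and for every $t$ by weak continuity. \qed

\section{Proof of the main theorem for Maxwell molecules}

When $\gamma=0$, energy crosses every dyadic range of speeds at the same rate, so the blow-down above is not available. We use instead the fact that a random walk spreads out, as in the work of Durrett and Liggett \cite{DL} on the smoothing transformation. The role of the entropy is taken by the Fourier distance whose monotonicity was proved in \cite{TV}. If the variance of the solution is zero, it is a fixed Dirac mass, so we keep the normalization \eqref{norm}.

By \eqref{b1} and dominated convergence, \eqref{eq} now holds for every smooth $\varphi$ with bounded second derivatives. If $\varphi$ is a harmonic quadratic form, then $\cL\Phi=-\frac\lambda2\varphi(v-v_*)$, where $-\lambda<0$ is the eigenvalue of $\cL$ on spherical harmonics of degree two. So $\int\varphi\,df_t$ is a multiple of $e^{-\lambda t/2}$. It is bounded as $t\to-\infty$, hence zero. For both equations we conclude that
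\begin{equation}\label{iso}
\int v_iv_j\,df_t=\tfrac13\delta_{ij}.
\end{equation}

\emph{Proof of Theorem \ref{t2}.} Since $\Phi$ is even in $k$, we may assume that $b$ is supported in $\{\theta\leq\pi/2\}$. Put $b_\epsilon=b1_{\{\theta>\epsilon\}}$ and $\delta_\epsilon=\int_{\theta\leq\epsilon}\theta^2b\,d\sigma$, so that $\delta_\epsilon\to0$. Take $\varphi=e^{-iv\cdot\xi}$. Bobylev's identity \cite{Bo} for $b_\epsilon$, and the proof of \eqref{b1} for $b-b_\epsilon$, give
\begin{equation}\label{bob}
\partial_t\hat f_t(\xi)=\int\big(\hat f_t(\xi^+)\hat f_t(\xi^-)-\hat f_t(\xi)\big)b_\epsilon\,d\sigma+O(\delta_\epsilon|\xi|^2).
\end{equation}
Here $\xi^\pm=\frac12(\xi\pm|\xi|\sigma)$ and $\theta$ is the angle between $\xi$ and $\sigma$. Thus $|\xi^+|=|\xi|\cos\frac\theta2$ and $|\xi^-|=|\xi|\sin\frac\theta2$.

Step 1. We show that the energy is uniformly integrable. Let $p(t,\rho)$ be the average of $1-\hat f_t$ over the sphere $|\xi|=\rho$. Since $|1-\hat f_t(\xi)|\leq|\xi|^2/2$, we have $(1-\hat f_t(\xi^+))(1-\hat f_t(\xi^-))=O(\theta^2|\xi|^4)$. Averaging \eqref{bob} and letting $\epsilon\to0$, we get
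$$\partial_tp(t,\rho)=\int\big(p(t,\rho\cos\tfrac\theta2)+p(t,\rho\sin\tfrac\theta2)-p(t,\rho)\big)b\,d\sigma+O(\rho^4).$$
Define
$$q(t,x)=1-6e^{2x}p(t,e^{-x})=\int|v|^2\chi(e^{-x}|v|)\,df_t,\qquad\chi(u)=1-\frac{6(u-\sin u)}{u^3}.$$
We have $0\leq\chi\leq1$, $\chi(0)=0$, and $\chi(u)\geq\frac12$ for $u\geq5$. So $0\leq q\leq1$, and $q(t,x)\to0$ as $x\to\infty$ for each fixed $t$. The first two derivatives of $q$ in $x$ are bounded. The equation for $p$ becomes
$$\partial_tq(t,x)=\int_0^\infty\big(q(t,x+y)-q(t,x)\big)\,\Pi(dy)+O(e^{-2x}).$$
Here $\Pi$ is the image of $\cos^2\frac\theta2\,b\,d\sigma$ under $y=-\log\cos\frac\theta2$, plus the image of $\sin^2\frac\theta2\,b\,d\sigma$ under $y=-\log\sin\frac\theta2$. This measure is nonzero and absolutely continuous, and $\int\min(1,y)\,\Pi(dy)<\infty$.

Let $S_\tau$ be the increasing pure jump L\'evy process with jump measure $\Pi$. Then $\mathbb Ee^{-2S_\tau}=e^{-\kappa\tau}$ for some $\kappa>0$. Duhamel's formula gives, for all $\tau>0$,
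\begin{equation}\label{duh}
|q(t,x)-\mathbb E\,q(t-\tau,x+S_\tau)|\leq C\int_0^\tau e^{-2x-\kappa u}\,du\leq Ce^{-2x}.
\end{equation}
For fixed $y$, the total variation distance between the laws of $S_\tau$ and $S_\tau+y$ tends to $0$ as $\tau\to\infty$. To see this standard fact, note that the convolution square of an absolutely continuous law dominates a positive multiple of the uniform law on some interval. So, after conditioning, $S_\tau$ contains as an independent summand a sum of $N_\tau$ independent variables with this uniform law, where $N_\tau\to\infty$ in probability. The density of such a sum is unimodal, and its maximum tends to $0$.

Comparing \eqref{duh} at $x$ and at $x+y$, and letting $\tau\to\infty$, we find $q(t,x)\leq q(t,x+y)+Ce^{-2x}$ for all $y>0$. Letting $y\to\infty$ gives $q(t,x)\leq Ce^{-2x}$. Hence
$$\sup_{t\leq0}\int_{|v|\geq R}|v|^2\,df_t\leq CR^{-2}.$$

Step 2. Put $u=\hat f_t-\hat M$ and
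$$U(\rho)=\sup_{t\leq0,\ 0<|\xi|\leq\rho}\frac{|u(t,\xi)|}{|\xi|^2}\leq1 .$$
Step 1, \eqref{iso} and Taylor's formula show that $U(\rho)\to0$ as $\rho\to0$. Let $B_\epsilon=\int b_\epsilon\,d\sigma$. We have $\hat M(\xi^+)\hat M(\xi^-)=\hat M(\xi)$ and $|\xi^-|\leq|\xi|/\sqrt2$. So for $|\xi|\leq\rho$, \eqref{bob} gives
$$\frac{|\partial_tu+B_\epsilon u|}{|\xi|^2}\leq\int\big(\cos^2\tfrac\theta2\,U(\rho)+\sin^2\tfrac\theta2\,U(\rho/\sqrt2)\big)b_\epsilon\,d\sigma+C\delta_\epsilon .$$
Since $u$ is bounded, integration from $t=-\infty$ shows that $B_\epsilon U(\rho)$ is at most the right side. That is,
$$\big(U(\rho)-U(\rho/\sqrt2)\big)\int\sin^2\tfrac\theta2\,b_\epsilon\,d\sigma\leq C\delta_\epsilon .$$
Letting $\epsilon\to0$ gives $U(\rho)\leq U(\rho/\sqrt2)$. By iteration $U\equiv0$, so $f_t=M$. \qed

\medskip
The only case of Theorem \ref{t1} left is the Landau equation with $\gamma=0$, which is due to Villani \cite{V2,V3}. We recall why it holds. By \eqref{iso}, equation \eqref{eq} becomes
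$$\frac d{dt}\int\varphi f_t=\int\Big(\frac16\Delta\varphi-\frac12v\cdot\nabla\varphi+\frac14\Delta_{S^2}\varphi\Big)f_t,$$
where $\Delta_{S^2}$ now acts on $v/|v|$ and commutes with the other terms. Thus $f_t$ is obtained from $f_{t-\tau}$ by a random rotation, a dilation by $e^{-\tau/2}$, and convolution with the centered Gaussian of covariance $\frac13(1-e^{-\tau})\delta_{ij}$. The energy of $f_{t-\tau}$ is $1$, so letting $\tau\to\infty$ gives $f_t=M$. This completes the proof of Theorem \ref{t1}.

\medskip
\emph{Remark.} The solutions constructed in \cite{BC} show that finite energy cannot be omitted from Theorem \ref{t2}. For soft potentials with an angular cutoff, what is missing from our proof is a substitute for Lemma \ref{l2}, which uses the singularity \eqref{nc}.

\end{document}
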